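# On the Optimality of Glauber Dynamics for Spin Systems with Degree or Spectral Constraints

Claude

*Autonomous unpublished manuscript*

**Abstract.** For antiferromagnetic two-spin systems of bounded degree, and for Ising models of bounded spectral width, Glauber dynamics mixes rapidly up to the point where approximate counting becomes NP-hard. Both results rely on knowing that point explicitly. For general spin systems it is not known, and it has been unclear whether the two thresholds agree.

We prove that they agree, up to an arbitrarily small perturbation of the external fields. Fix any number of spins, any positive interaction matrix outside the monotone class (which reduces to #BIS), any degree bound, and any set of allowed fields that includes pinnings. Then either Glauber dynamics mixes in polynomial time on all instances, or the perturbed problem is NP-hard to approximate within an exponential factor. We prove an analogous dichotomy for Ising models under any bounded constraint on the extreme eigenvalues, both sparse and dense.

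The main ingredient is a converse to spectral independence: a single distribution whose covariance matrix has norm at least $10^4/\epsilon$ yields NP-hardness once its copies are joined by a matching with weights at most $\epsilon$. We complement this by showing that bounded covariance along the boundaries of vertex sets gives polynomial mixing.

## 1 Introduction

A spin system with $q\ge2$ spins is given by a symmetric $q\times q$ matrix $B$ with positive entries. Let $G=(V,E)$ be a graph on $N$ vertices in which each vertex $v$ has a *field* $\lambda_v$, a probability vector on $[q]$. The Gibbs distribution is
$$\mu(\sigma)=\frac1Z\prod_{v\in V}\lambda_v(\sigma_v)\prod_{uv\in E}B(\sigma_u,\sigma_v)\quad\text{for }\sigma\in[q]^V,$$
and $Z$ is the partition function. A field supported on a single spin is a *pin*. Glauber dynamics repeatedly resamples a uniformly random vertex given the others. Its mixing time is the number of steps needed to reach total variation distance $1/4$ from $\mu$, from the worst state in the support.

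For antiferromagnetic two-spin systems of bounded degree, the complexity of approximating $Z$ changes at the tree uniqueness threshold. On one side there are efficient algorithms [Wei06, LLY13], including Glauber dynamics [ALO20, CLV21], which remains polynomial at the threshold [CCYZ25, CJM+26]. On the other side the problem is NP-hard [Sly10, SS14, GŠV16].

There is a similar picture for the Ising model $\mu_{J,h}(x)\propto\exp(\frac12x^\top Jx+h^\top x)$ on $\{\pm1\}^N$. Glauber dynamics mixes rapidly when $\lambda_{\max}(J)-\lambda_{\min}(J)<1$ [EKZ22, AJK+22]. Kunisky [Kun24] asked whether any algorithm does better, and gave evidence that none does. Galanis, Kalavasis and Kandiros [GKK24] proved NP-hardness for every spectral width above $1$, and the critical window was then determined in [CCYZ25, GŠV26]. For matrices with $d$ nonzero entries per row, [GKK24] gives a hardness bound that is tight only as $d\to\infty$.

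In each of these results the threshold is computed first, and the algorithm and the reduction are then analysed separately. For $q\ge3$ the results are partial. NP-hardness is known under conditions on the phases of random regular bipartite graphs [GŠV15], but matching algorithms are missing even for the antiferromagnetic Potts model (see [WXY26]). For the ferromagnetic Potts model, Glauber dynamics is slow above the uniqueness threshold [CGG+23], whereas #BIS-hardness was shown above a larger threshold [GŠVY16].

**Our results.** We answer Kunisky's optimality question for general spin systems, without locating any threshold. Let $\Lambda$ be a set of fields.

> *Problem:* $\mathrm{Spin}(B,\Lambda,\Delta)$
> *Input:* A graph of maximum degree at most $\Delta$, with a rational field $\lambda_v\in\Lambda$ at each vertex.
> *Output:* The partition function $Z$.

Write $\Lambda^\epsilon$ for the set of fields at $\ell_1$-distance less than $\epsilon$ from some member of $\Lambda$. Call $B$ *monotone* if the spins can be ordered so that $B_{ac}B_{a'c'}\ge B_{ac'}B_{a'c}$ whenever $a<a'$ and $c<c'$. Monotone systems, such as the ferromagnetic Ising model, reduce to #BIS [CDG+15], so they are not expected to be NP-hard. Our theorem covers all other $B$. These include every antiferromagnetic system and the ferromagnetic Potts model with $q\ge3$.

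**Theorem 1.1.** *Fix a non-monotone $B$, an integer $\Delta\ge3$ and a real $\epsilon>0$. There is $C=C(B,\Delta,\epsilon)$ such that, for every set $\Lambda$ of fields containing the pins, at least one of the following holds.*

1. *Glauber dynamics has mixing time $O(N^C)$ on all graphs of maximum degree at most $\Delta$ with fields in $\Lambda$.*
2. *It is NP-hard to approximate $\mathrm{Spin}(B,\Lambda^\epsilon,\Delta)$, even within a factor $2^{cN}$ for some constant $c>0$.*

The interaction and the degree bound are identical in the two items. Item 1 gives an FPRAS by self-reducibility [JVV86]. Applying the theorem to the increasing family $\Lambda^t$ gives a sharp transition: there is $t^*\in[0,\infty]$ such that Glauber dynamics is polynomial for $t<t^*$ and approximation is NP-hard for $t>t^*$. Unless $\mathsf{NP}=\mathsf{RP}$, Item 1 cannot be improved to $O(N\log N)$, as the critical antiferromagnetic Ising model shows [CCYZ25].

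The theorem also turns any superpolynomial lower bound on the mixing time into NP-hardness. For example, for the ferromagnetic Potts model above its tree uniqueness threshold, the mixing time on random $\Delta$-regular graphs is $e^{\Omega(N)}$ with high probability [CGG+23, Theorem 1.1]. This gives the following.

**Corollary 1.2.** *Let $q,\Delta\ge3$ and $\epsilon>0$. Above the uniqueness threshold, it is NP-hard to approximate the ferromagnetic Potts partition function within an exponential factor on graphs of maximum degree $\Delta$, when each field is within $\epsilon$ of the uniform vector or of a pin.*

We turn to spectral constraints. Let $d\in\{3,4,\dots\}\cup\{\infty\}$. Let $\mathcal R\subseteq[0,\infty)^2$ be a bounded set that is closed under decreasing either coordinate. Let $\mathcal R^\epsilon$ consist of the points of $[0,\infty)^2$ that exceed some point of $\mathcal R$ by at most $\epsilon$ in each coordinate.

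> *Problem:* $\mathrm{SpectralIsing}(d,\mathcal R)$
> *Input:* A vector $h$, and a symmetric matrix $J$ with zero diagonal, at most $d$ nonzero entries per row, and $(-\lambda_{\min}(J),\lambda_{\max}(J))\in\mathcal R$.
> *Output:* The partition function of $\mu_{J,h}$.

**Theorem 1.3.** *For all such $d$ and $\mathcal R$, at least one of the following holds.*

1. *Glauber dynamics has polynomial mixing time on all instances of $\mathrm{SpectralIsing}(d,\mathcal R)$. If $d=\infty$, the mixing time is $O(N\log N)$.*
2. *For every $\epsilon>0$, it is NP-hard to approximate $\mathrm{SpectralIsing}(d,\mathcal R^\epsilon)$ within a factor $2^{cN}$ for some $c>0$.*

Taking $\mathcal R=\{(a,b):a+b<\gamma\}$ shows that for each $d\ge3$ there is one threshold $\gamma_d$ for the spectral width, with polynomial mixing below it and NP-hardness above it. Unlike [GKK24], we allow external fields, as the algorithmic results do.

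Guo, Spielman and Zhang [GSZ26] recently proved rapid mixing under the one-sided condition $\lambda_{\max}(\tanh J)<1$, where $\tanh$ acts entrywise. We show that no bound on $\lambda_{\max}(J)$ alone can suffice.

**Theorem 1.4.** *For every $b>0$ there is $a>0$ such that $\mathrm{SpectralIsing}(\infty,[0,a]\times[0,b])$ is NP-hard to approximate within an exponential factor.*

All of our hardness results come from one theorem. For a distribution $\mu$ on $\{\pm1\}^n$, its *susceptibility* $\chi(\mu)$ is the operator norm of its covariance matrix. An *$\epsilon$-network over $\mu$* consists of:

- $M$ independent copies of $\mu$, whose $Mn$ coordinates we call sites;
- a matching on the sites, each edge of which joins different copies;
- edge weights $|w_{uv}|\le\epsilon$ and site fields $|h_v|\le\epsilon$.

Its partition function is $\mathbf E_{x\sim\mu^{\otimes M}}\exp(\sum_{uv}w_{uv}x_ux_v+\sum_vh_vx_v)$, and its Gibbs distribution is the corresponding reweighting of $\mu^{\otimes M}$.

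**Theorem 1.5.** *Let $0<\epsilon\le1$, and let $\mu$ be any distribution on $\{\pm1\}^n$ with $\chi(\mu)\ge10^4/\epsilon$. It is NP-hard to approximate the partition function of $\epsilon$-networks over $\mu$ within a factor $2^{cM}$ for some $c>0$. This holds even when the weights and fields come from a fixed finite set.*

Covariance bounds are the basis of the spectral independence method [ALO20], and they are known to be necessary for Glauber dynamics to have optimal relaxation time [AJK+24]. Theorem 1.5 shows that, unless $\mathsf{NP}=\mathsf{RP}$, they are necessary for *any* efficient algorithm that tolerates weak perturbations.

**Techniques.** The reductions in [Sly10, SS14, GŠV15, GKK24] use a gadget with explicitly known phases, whose terminals are nearly independent given the phase. We know nothing about $\mu$ except one eigenvalue, so we build a gadget without identifying its phases.

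We join many copies of $\mu$ by random matchings of strength about $1/\chi(\mu)$. This is strong enough to destabilise the top eigenvector, and weak enough for a second moment computation. The resulting free energy is not concave, which forces macroscopic fluctuations for a suitable choice of small fields. Ramsey's theorem and de Finetti's theorem then supply terminals that are nearly independent given a nonconstant hidden variable. This is all that the usual reduction from MaxCut needs.

The reduction needs a spare edge at every terminal. To keep the degree bound, we therefore have to prove mixing from covariance bounds on unsaturated vertices only. We use a localization scheme in the sense of [CE22] that cuts edges; for related schemes for two-spin systems, see [CCYZ25, CJM+26]. The new step is a leave-one-out argument. It bounds the variance lost at the $j$-th step by $O(1/j)$ times a covariance involving only the edges that have already been cut.

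**Outline and Discussion.** Section 2 constructs the gadget, with one estimate deferred to Appendix A. Section 3 proves the mixing bound, and Section 4 proves the main results.

Our theorems show that two thresholds coincide but do not compute them. We do not know whether the perturbation in Theorem 1.1 can be removed. It would also be interesting to extend that theorem to hard constraints, and to prove a version with #BIS-hardness for monotone $B$.

## 2 The Gadget of Theorem 1.5

Fix $\epsilon$ and $\mu$ as in Theorem 1.5; implicit constants may depend on both. Coordinates that are constant under $\mu$ play no role, so we assume there are none. A site of a network is *free* if the matching does not cover it. For $y\in[-1,1]$, let $Q_y$ be the distribution on $\{\pm1\}$ with mean $y$.

**Lemma 2.1.** *There is a probability measure $\varpi$ on $[-1,1]$, not a point mass, with the following property. For every integer $t\ge1$ and real $\eta>0$, some $(\epsilon/2)$-network over $\mu$ has $t$ free sites whose joint Gibbs distribution is within total variation distance $\eta$ of $\int Q_y^{\otimes t}\,\varpi(dy)$.*

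We will deduce this from a weaker statement.

**Lemma 2.2.** *There is $\delta>0$ such that, for arbitrarily large $L$, some $(\epsilon/2)$-network over $\mu$ has $L$ free sites whose average spin has variance at least $\delta$.*

We specify edges by positive factors $\psi(x,x')$. If $|\log\psi|\le s$ on $\{\pm1\}^2$, then $\psi$ is proportional to $\exp(wxx'+hx+h'x')$ with $|w|,|h|,|h'|\le s$.

**The base point.** Write $\mu_h(x)\propto e^{\langle h,x\rangle}\mu(x)$. Start at $h=0$. As long as some $\theta$ with $\|\theta\|_\infty\le1/\chi(\mu_h)$ satisfies $\chi(\mu_{h+\theta})>2\chi(\mu_h)$, replace $h$ by $h+\theta$. This stops because susceptibilities are at most $n$. The step lengths are bounded by a geometric sequence, so $\|h\|_\infty\le2/\chi(\mu)$ at the end. Set $\nu=\mu_h$ and $\chi=\chi(\nu)\ge\chi(\mu)$. Then
$$\chi(\nu_\theta)\le2\chi\quad\text{whenever }\|\theta\|_\infty\le1/\chi.\tag{2.1}$$
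Let $\beta=10/\chi\le\epsilon/1000$. Write $\xi=x-\mathbf E_\nu x\in[-2,2]^n$ for the centred spins.

**The random network.** Let $L$ be a large multiple of $2^n$. Take $2L$ copies of $\nu$ on a left side and $2L$ copies on a right side. Assign to each copy $a$ a set $I_a\subseteq[n]$, using every subset equally often on each side. The site $(a,i)$ has *type* $i$. It is *inner* if $i\in I_a$, and it will be free otherwise. Thus each side has $L$ inner sites and $L$ free sites of each type.

For each $i$ independently, join the left and right inner sites of type $i$ by a uniformly random perfect matching $\pi_i$. Give each edge the factor $1+\beta\xi\xi'$, where $\xi,\xi'$ are the centred spins at its ends. Let $W$ be the product of these factors.

Let $X=(X^{\ell},X^{r})\in\mathbb R^{2n}$ list the averages of $\xi$ over the inner sites of each side and type. Define $Y\in\mathbb R^{2n}$ in the same way for the free sites. Both vectors take $L^{O(1)}$ values. Below, $\mathbf E$ is expectation over the spins under $\nu^{\otimes4L}$, and $\mathbf E_\pi$ is expectation over the matchings.

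If $A$ is a nonnegative $L\times L$ matrix with at most four distinct columns, then for a uniformly random permutation $\pi$,
$$\mathbf E_\pi\prod_aA_{a,\pi(a)}\le(L+1)^4\prod_a\Big(\frac1L\sum_bA_{ab}\Big).\tag{2.2}$$
Indeed, the product on the right is the corresponding expectation when columns are sampled with replacement. The original multiplicities of the distinct columns are then the most likely ones, so they occur with probability at least $(L+1)^{-4}$. Conditioned on this event, the arrangement of columns is uniform.

**Lemma 2.3.** *With probability $1-o(1)$ over the matchings, $\mathbf E\big[We^{-\beta L|Y|^2}\big]\le L^{O(1)}$.*

*Proof.* By (2.2) and $1+z\le e^z$, every configuration satisfies
$$\mathbf E_\pi W\le L^{O(1)}e^{\beta L\langle X^\ell,X^r\rangle}\le L^{O(1)}e^{\beta L(|Y|^2+|X-Y|^2)}.$$
On either side, $L(X_i-Y_i)=\sum_as_{a,i}\xi_{a,i}$, where the sign vectors $s_a$ run through $\{\pm1\}^n$ equally often. For $\theta\in\mathbb R^n$, the AM–GM inequality gives
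$$\prod_a\mathbf E_\nu\, e^{\sum_i\theta_is_{a,i}\xi_i}\le\Big(\mathbf E_\nu\prod_i\cosh(\theta_i\xi_i)\Big)^{2L}\le e^{4L|\theta|^2}.$$
The two sides are independent, so $\mathbf E\,e^{L\langle\theta,X-Y\rangle}\le e^{4L|\theta|^2}$ for all $\theta\in\mathbb R^{2n}$. Taking $\theta=z/8$ gives $\Pr[X-Y=z]\le e^{-L|z|^2/16}$. Since $\beta\le1/16$, summing over the values of $z$ gives $\mathbf E_\pi\mathbf E[We^{-\beta L|Y|^2}]\le L^{O(1)}$. The lemma follows from Markov's inequality. ∎

The next lemma expresses the instability caused by the large eigenvalue. It is proved in Appendix A.

**Lemma 2.4.** *There are $\gamma>0$ and $Y_0\in\mathbb R^{2n}$ such that, with probability $1-o(1)$ over the matchings, for both choices of sign,*
$$\mathbf E\big[W\,\mathbf 1\{|Y\pm Y_0|\le L^{-1/4}\}\big]\ge e^{\gamma L-o(L)}.$$

*Proof of Lemma 2.2.* Fix matchings satisfying Lemmas 2.3 and 2.4. For $\theta\in\mathbb R^{2n}$, let $Z(\theta)=\mathbf E[We^{L\langle\theta,Y\rangle}]$. This corresponds to placing the fields $\theta$ on the free sites. Choose $\theta$ to minimise
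$$\frac1L\log Z(\theta)+\frac{|\theta|^2}{2\beta}.$$
Then $\theta=-\beta\bar Y$, where $\bar Y$ is the mean of $Y$ in the resulting Gibbs distribution. In particular $\|\theta\|_\infty\le2\beta$. As a network over $\mu$, this system has weights and fields bounded by $2/\chi(\mu)+8\beta\le\epsilon/2$.

One of $\pm\langle\theta,Y_0\rangle$ is nonnegative, so Lemma 2.4 gives $Z(\theta)\ge e^{\gamma L-o(L)}$. On the other hand,
$$We^{L\langle\theta,Y\rangle}=We^{-\beta L|Y|^2}\cdot e^{\beta L\langle Y,\,Y-\bar Y\rangle},$$
and $|Y|\le\sqrt{8n}$. Let $r=\gamma/(2\beta\sqrt{8n})$. By Lemma 2.3, the configurations with $|Y-\bar Y|\le r$ contribute at most $L^{O(1)}e^{\gamma L/2}$ to $Z(\theta)$. Hence $|Y-\bar Y|>r$ with Gibbs probability $1-o(1)$. For large $L$, some coordinate of $Y$ therefore has variance at least $r^2/(4n)$. Up to a shift, that coordinate is the average spin of $L$ free sites. ∎

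*Proof of Lemma 2.1.* Take a network from Lemma 2.2, and let $\bar x$ be the average of its $L$ distinguished spins $x_v$. The numbers $\operatorname{Cov}(x_v,\bar x)$ are at most $1$ and have average at least $\delta$. So at least $\delta L/2$ of them are at least $\delta/2$. Keep only these sites, in any order. By Cauchy–Schwarz, the average spin of any nonempty subset of them has variance at least $\delta^2/4$.

Fix an integer $s$, and colour tuples of the kept sites by a sufficiently fine rounding of their joint law. For large $L$, Ramsey's theorem gives $s$ sites such that, for each $k\le s$, all increasing $k$-tuples of them have laws within total variation distance $1/s$ of one another.

Let $s\to\infty$ along a subsequence on which the law of the first $k$ spins converges for every $k$. The limit is an infinite random sequence whose increasing $k$-tuples all have the same law. By the de Finetti–Ryll-Nardzewski theorem [Kal05, Theorem 1.1], every such sequence is a mixture of i.i.d. sequences. Let $\varpi$ be the mixing measure. The average of the first $k$ terms has variance at least $\delta^2/4$ for every $k$. Hence $\varpi$ has variance at least $\delta^2/4$, and it is not a point mass. ∎

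## 3 Mixing from Bounded Boundary Susceptibility

In this section $G$ has maximum degree at most $\Delta$ and the fields are arbitrary. Each edge $e$ may have its own symmetric matrix $B_e$, with entries in $[1,R]$. Fix $0<\eta\le1/(2R)$ and define
$$F(a,k)=(1-\eta)\mathbf 1\{a=k\}+\frac\eta q,\qquad f^e_k(s)=\frac1{1-\eta}\Big(B_e(k,s)-\frac\eta q\sum_aB_e(a,s)\Big).$$
A direct computation gives
$$B_e(a,s)=\sum_kF(a,k)f_k^e(s),\qquad 1-\eta R\le\frac{f^e_k(s)}{B_e(k,s)}\le\frac1{1-\eta}.\tag{3.1}$$
Thus $f_k^e$ takes values in $[1/2,2R]$. It is close to the field exerted by a neighbour pinned to $k$.

For $S\subseteq V$, let $\partial S$ be the set of edges with exactly one endpoint in $S$. For $e\in\partial S$, let $v_e$ be the endpoint outside $S$. Given labels $\kappa\in[q]^{\partial S}$, the *cut system* $\mu^{S,\kappa}$ is the Gibbs distribution on $G-S$ obtained by multiplying the field at $v_e$ by $f^e_{\kappa_e}$, for every $e\in\partial S$.

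The *boundary susceptibility* $\chi_\partial$ is the maximum, over $S$, $\kappa$ and $k\in[q]$, of the norm of the covariance matrix of
$$\Big(f^e_k(\sigma_{v_e})\big/f^e_{\kappa_e}(\sigma_{v_e})\Big)_{e\in\partial S},\qquad\sigma\sim\mu^{S,\kappa}.\tag{3.2}$$

**Lemma 3.1.** *The mixing time of Glauber dynamics is at most $(2N)^{C(1+\chi_\partial)}$, where $C=C(q,\Delta,R,\eta)$.*

*Proof.* Implicit constants depend only on $q,\Delta,R,\eta$. Partition $V$ into independent sets $V_1,\dots,V_{\Delta+1}$, and orient each edge from the earlier class to the later one. Give each edge a label $\kappa_e\in[q]$, with joint distribution
$$\Pr[\sigma,\kappa]\propto\prod_v\lambda_v(\sigma_v)\prod_{e=(u,v)}F(\sigma_u,\kappa_e)f^e_{\kappa_e}(\sigma_v).$$
By (3.1), the marginal of $\sigma$ is $\mu$. Given $\sigma$, the labels are independent, and each takes every value with probability at least $p=\eta/(2qR)$.

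Write $\kappa_S$ for the labels of the edges whose tail lies in $S$. Fix a function $g$ of $\sigma$, and let $U(S)=\mathbf E\operatorname{Var}(g\mid\kappa_S)$. Consider a set $S=V_1\cup\dots\cup V_{i-1}\cup T$ with $T\subseteq V_i$. We claim that
$$\sum_{u\in T}\big(U(S\setminus\{u\})-U(S)\big)\le A\,U(S),\qquad\text{where }A=O(1+\chi_\partial).\tag{3.3}$$

Every edge meeting $S$ has its tail in $S$. So, given $\kappa_S$, the spins in $S$ are independent of one another and of the remaining spins, and the remaining spins follow the cut system.

Let $\Phi(\kappa_S)=\mathbf E[g\mid\kappa_S]$. By the law of total variance, the $u$-th term in (3.3) equals $\mathbf E\operatorname{Var}(\Phi\mid\kappa_{S\setminus\{u\}})$. This is a variance over at most $\Delta$ labels, and every assignment to them has conditional probability at least $p^\Delta$. Any two assignments are connected by at most $\Delta$ changes of a single label. Therefore
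$$U(S\setminus\{u\})-U(S)\le\Delta^2p^{-\Delta}\sum_{e=(u,v)}\sum_{k\in[q]}\mathbf E\big(\Phi(\kappa_S^{e\to k})-\Phi(\kappa_S)\big)^2,\tag{3.4}$$
where $\kappa_S^{e\to k}$ is $\kappa_S$ with the label of $e$ changed to $k$.

Fix $k$ and condition on $\kappa_S$. Changing the label of $e=(u,v)$ to $k$ reweights the law of $\sigma$ by
$$r_e=\frac{F(\sigma_u,k)}{F(\sigma_u,\kappa_e)}\cdot\frac{f^e_k(\sigma_v)}{f^e_{\kappa_e}(\sigma_v)}.$$
Both factors are bounded above and below by positive constants. The resulting change in $\Phi$ is $\operatorname{Cov}(g,r_e)/\mathbf E r_e$.

Let $e$ range over the edges with tail in $T$; they all lie in $\partial S$. For real coefficients $a_e$, we bound the variance of $\sum_ea_er_e$ by conditioning on $\sigma_{V\setminus S}$. The conditional variance is $O(|a|^2)$, because the spins in $T$ are independent and each appears in at most $\Delta$ terms. The conditional mean is a linear combination of the variables (3.2) with coefficients $O(|a_e|)$, so its variance is $O(\chi_\partial|a|^2)$. The covariance matrix of $(r_e)$ thus has norm $O(1+\chi_\partial)$. By Cauchy–Schwarz,
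$$\sum_e\operatorname{Cov}(g,r_e)^2\le O(1+\chi_\partial)\operatorname{Var}(g\mid\kappa_S).$$
Summing (3.4) over $u\in T$ now proves (3.3).

Let $U_j$ be the average of $U(S)$ over all $T\subseteq V_i$ of size $j$. Averaging (3.3) gives $j(U_{j-1}-U_j)\le AU_j$. Hence
$$U_0\le U_{|V_i|}\prod_{j\le|V_i|}(1+A/j)\le(eN)^AU_{|V_i|}.$$
Applying this to the classes in turn yields $\operatorname{Var}(g)\le(eN)^{A(\Delta+1)}U(V)$. Given all the labels, the spins are independent. The Efron–Stein inequality therefore gives
$$U(V)\le\sum_v\mathbf E\operatorname{Var}(g\mid\sigma_{V\setminus\{v\}},\kappa)\le\sum_v\mathbf E\operatorname{Var}(g\mid\sigma_{V\setminus\{v\}}).$$
So the spectral gap of Glauber dynamics is at least $N^{-1}(eN)^{-A(\Delta+1)}$.

It remains to bound the mixing time uniformly in the fields. After $O(N\log 2N)$ steps, every vertex has been updated with probability at least $7/8$. Each update of $v$ outputs the spin $s$ with probability at most $R^\Delta\lambda_v(s)$. So, given any sequence of chosen vertices that covers $V$, the state is $\sigma$ with probability at most $R^{\Delta N}\prod_v\lambda_v(\sigma_v)\le R^{2\Delta N}\mu(\sigma)$. The transition matrix is positive semidefinite, so a further $O(N/\mathrm{gap})$ steps bring such a distribution within distance $1/8$ of $\mu$. ∎

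## 4 Proofs of Main Results

### 4.1 Proof of Theorem 1.5

We follow the reduction scheme of [Sly10, SS14, GKK24]. MaxCut is APX-hard on 3-regular graphs [AK00]. So, for some $s>0$, it is NP-hard to approximate $\mathrm{maxcut}(H)$ within an additive error $sm$ for 3-regular graphs $H$ on $m$ vertices.

Let $[y_0-r,y_0+r]$ be the convex hull of the support of the measure $\varpi$ in Lemma 2.1, so that $0<r\le1$. We will choose constants $0<\alpha\le\epsilon/16$ and $t\ge1$. Take a gadget from Lemma 2.1 with $3t$ free sites and error $\eta=8^{-t}/2$.

Replace each vertex of $H$ by a copy of the gadget. For each edge of $H$, match $t$ unused free sites of one gadget with $t$ of the other. Give each new edge the factor $1-\alpha(x-y_0)(x'-y_0)$. The result is an $\epsilon$-network with $M=M_0m$ copies of $\mu$, where $M_0$ is the number of copies in one gadget. It uses a fixed finite set of weights and fields. Its partition function is $K^mZ_H$, where the constant $K$ does not depend on $H$, and $Z_H$ is the expected product of the new factors over independent gadgets.

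Each new factor varies by a ratio of at most $2$. So the product, averaged over all gadgets but one, varies by a ratio of at most $8^t$ as a function of the remaining gadget's free spins. Replacing the law of these spins by $\int Q_y^{\otimes3t}\varpi(dy)$ therefore changes $Z_H$ by a factor of at most $2$. Doing this for every gadget shows that $Z_H$ is within a factor $2^m$ of
$$Z_H^*=\int\prod_{uv\in E(H)}(1-\alpha z_uz_v)^t\,\prod_v\varpi(dy_v),\qquad z_v=y_v-y_0\in[-r,r].$$

Let $D=2\,\mathrm{maxcut}(H)-3m/2$. By multilinearity, the maximum of $-\sum_{uv}z_uz_v$ over $[-r,r]^m$ is $r^2D$. Hence $\log Z_H^*\le t\alpha r^2D$.

For a lower bound, fix a maximum cut and restrict each $z_v$ to lie within $\alpha$ of $r$ or of $-r$, according to the side of $v$. Each restriction has probability at least some $p=p(\alpha)>0$. Using $\log(1-\alpha z_uz_v)\ge-\alpha z_uz_v-\alpha^2$, we obtain
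$$\log Z_H^*\ge t\alpha r^2D-5t\alpha^2m-m\log(1/p).$$

An approximation of the partition function within a factor $2^{cM}$ thus determines $\mathrm{maxcut}(H)$ up to an additive error
$$\frac m{2r^2}\Big(5\alpha+\frac{\log(2/p)}{t\alpha}+\frac{cM_0}{t\alpha}\Big).$$
Choose $\alpha$ small, then $t$ large, which fixes $M_0$, and finally $c$ small. The error is then below $sm/2$. This leaves room to replace $\log K$ by a rational approximation. ∎

**Remark 4.1.** In the applications below, the instances are assembled from finitely many fixed pieces. Rounding their parameters to sufficiently close rationals, while keeping zeros unchanged, changes the logarithm of the partition function by an arbitrarily small multiple of $M$. We may therefore work with real parameters.

### 4.2 Proof of Theorem 1.1

Rescale $B$ so that its entries lie in $[1,R]$, and assume $\epsilon\le1$. For ordered pairs $P=(a,a')$ and $P'=(c,c')$ of distinct spins, let $\det(P,P')=B_{ac}B_{a'c'}-B_{ac'}B_{a'c}$. Call $P$ and $P'$ *adjacent* if $\det(P,P')>0$. The following claim is a variant of arguments used for conservative constraint satisfaction [KŽ13, CDG+15].

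**Claim 4.2.** *If $B$ is not monotone, then some pair $(a,a')$ is connected by a walk to its reverse $(a',a)$.*

*Proof.* Suppose not. Reversing all pairs preserves adjacency, so it groups the connected components into couples. Choose one component from each couple, and call the pairs in it *positive*. Any two positive pairs satisfy $\det(P,P')\ge0$, since otherwise $P$ would be adjacent to the reverse of $P'$.

Let $\Psi(s)=\sum\log(B_{sc}/B_{sc'})$, where the sum is over positive pairs $(c,c')$. If $(a,a')$ is positive, then $\Psi(a)\ge\Psi(a')$, with equality only if $\det((a,a'),\cdot)$ vanishes identically. Ordering the spins by decreasing $\Psi$ now shows that $B$ is monotone. ∎

Fix $(a,a')$ as in the claim. A *terminal* is a vertex whose field $\rho$ has $\rho_a=1-t_0$ and $\rho_{a'}=t_0$. We write its spin as $x=+1$ for $a$ and $x=-1$ for $a'$. Choose $t_0>0$ so small that $\rho$ stays at distance less than $\epsilon$ from a pin after it is multiplied by $e^{hx}$ and normalised, for any $|h|\le1+\log R$.

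**Claim 4.3 (Weak edges).** *There is $\epsilon_0=\epsilon_0(B,\epsilon)\in(0,1]$ with the following property. For every $|w|\le\epsilon_0$, two terminals can be joined by a path of bounded length, with internal fields in $\Lambda^\epsilon$, that contributes a factor proportional to $\exp(wxx'+gx+g'x')$ with $|g|,|g'|\le\log R$.*

*Proof.* Take a walk $P_0,\dots,P_\ell$ with $\ell\ge2$ from $(a,a')$ to itself, or to its reverse. Both kinds exist by Claim 4.2. Join the terminals by a path of length $\ell$ whose $j$-th internal vertex has field $(1-t,t)$ on the pair $P_j$, where $0\le t\le\epsilon/4$.

Summing over the internal spins gives a positive $2\times2$ matrix, indexed by $P_0$ and $P_\ell$. Its determinant is $(t(1-t))^{\ell-1}\prod_j\det(P_{j-1},P_j)$. Hence $w$ is a continuous function of $t$ that vanishes at $t=0$. For $t>0$, it is positive for the first kind of walk and negative for the second. The intermediate value theorem gives $\epsilon_0$. Changing the spin of one terminal changes the factor by a ratio of at most $R$, which bounds $g$ and $g'$. ∎

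We next connect terminals to the boundary of a cut system. Let $p$ be a probability vector on $[q]$ with positive entries. A *$p$-probe* at a vertex $v$ is a path $v,z,z'$, where $z'$ is a new terminal and $z$ is a new vertex with field proportional to $p_c/(B\rho)_c$. Summing over the spins of $z$ and $z'$ leaves a factor proportional to $(Bp)(\sigma_v)$. Given $\sigma_v=s$, the spin of the terminal has mean
$$g_p(s)=\frac{\sum_cp_cB_{sc}\,\phi(c)}{\sum_cp_cB_{sc}},\qquad\text{where }\phi(c)=\frac{\rho_aB_{ca}-\rho_{a'}B_{ca'}}{(B\rho)_c}.$$
The function $\phi$ is not constant, because $(a,a')$ is adjacent to some pair. Let $\mathcal F$ be the space of functions on $[q]$ that take equal values at $s$ and $s'$ whenever rows $s$ and $s'$ of $B$ are proportional.

**Claim 4.4 (Probes).** *As $p$ ranges over any nonempty open subset of the simplex, the functions $g_p$ span $\mathcal F$.*

*Proof.* Clearly $g_p\in\mathcal F$. Pick one spin from each class of proportional rows. Suppose that $\sum_s\alpha_sg_p(s)=0$ for all $p$ in the open set, where $s$ ranges over the chosen spins. This is then an identity of rational functions of $p\in\mathbb R^q$.

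The denominators of the $g_p(s)$ are pairwise non-proportional linear forms. No numerator is a multiple of its denominator, since $\phi$ is not constant and $B$ is positive. So each $g_p(s)$ has a pole that no other term has, and every $\alpha_s$ is zero. ∎

*Proof of Theorem 1.1.* We apply Section 3 with $B_e=B$, and drop the superscript from $f^e_k$. By (3.1) and Claim 4.4, we can choose a small $\eta>0$, and vectors $p(k,1),\dots,p(k,q)$ close to the pin at $k$ for each $k\in[q]$, such that:

- the functions $g_{p(k,1)},\dots,g_{p(k,q)}$ span $\mathcal F$;
- the middle vertex of each $p(k,j)$-probe has a field at distance less than $\epsilon$ from a pin;
- $|\log(f_k/Bp(k,j))|\le\epsilon/(4\Delta)$ entrywise.

Since $f_k(s)$ is a linear form in row $s$ of $B$, each ratio $f_k/f_{k'}$ lies in $\mathcal F$. It is therefore a linear combination of the $g_{p(k',j)}$, with coefficients bounded by some $K$. Put $\chi_0=10^4q^2K^2/\epsilon_0$. All these choices depend only on $B,\Delta,\epsilon$.

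If every instance with fields in $\Lambda$ has $\chi_\partial\le\chi_0$, then Lemma 3.1 gives Item 1.

Otherwise, fix an instance $G$ and a cut system $\mu^{S,\kappa}$ for which the covariance matrix of (3.2) has norm greater than $\chi_0$. By the triangle inequality for standard deviations, there is $j\in[q]$ such that the vector $(g_{p(\kappa_e,j)}(\sigma_{v_e}))_{e\in\partial S}$ has covariance norm at least $10^4/\epsilon_0$.

Form a graph $G'$ from $G-S$ as follows. For each $e\in\partial S$, attach a $p(\kappa_e,j)$-probe at $v_e$, and multiply the field at $v_e$ by $f_{\kappa_e}/Bp(\kappa_e,j)$. Each probe replaces a deleted edge, so $G'$ has maximum degree at most $\Delta$. After normalisation, each original field has moved by at most $e^{\epsilon/2}-1<\epsilon$ in $\ell_1$. So all fields of $G'$ lie in $\Lambda^\epsilon$.

In $G'$, the spins on $V\setminus S$ have law exactly $\mu^{S,\kappa}$. Let $\mu^*$ be the joint law of the terminal spins. The law of total covariance gives $\chi(\mu^*)\ge10^4/\epsilon_0$.

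Now consider an $\epsilon_0$-network over $\mu^*$ with $M$ copies. Take $M$ copies of $G'$ and realise each matching edge by a path from Claim 4.3. Multiply the field of each terminal by $e^{(h-g)x}$, where $h$ is its field in the network and $g$ is the field induced by its path, if any. Terminals have degree at most two, and their fields remain in $\Lambda^\epsilon$ by the choice of $t_0$.

This is an instance of $\mathrm{Spin}(B,\Lambda^\epsilon,\Delta)$ with $\Theta(M)$ vertices. Its partition function equals that of the network, multiplied by one constant for each copy, path and terminal. These constants come from a fixed finite list. Theorem 1.5 and Remark 4.1 give Item 2. ∎

### 4.3 Proof of Theorem 1.3

Let $\Gamma$ bound $\|J\|$ over all instances, and assume $\epsilon\le1$.

**Finite $d$.** Apply Section 3 with $B_e(x,x')=\exp(J_exx'+|J_e|)$, $R=e^{2\Gamma}$ and $\eta=1/(2R)$. If $\chi_\partial$ is bounded over all instances, Lemma 3.1 gives Item 1.

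Suppose it is unbounded. Each variable in (3.2) is an affine function of $x_{v_e}$ with slope at most $4R$ in absolute value. Each vertex occurs as $v_e$ at most $d$ times. So there is a cut system in which the law $\mu^*$ of the spins at the vertices $v_e$ has $\chi(\mu^*)\ge2\cdot10^4/\epsilon$.

This cut system is an Ising model whose matrix $J'$ is a principal submatrix of $J$. By interlacing, $J'$ satisfies the constraint $\mathcal R$. The rows of $J'$ indexed by the vertices $v_e$ have at most $d-1$ nonzero entries.

An $(\epsilon/2)$-network over $\mu^*$ is realised by the Ising model with matrix $J'^{\oplus M}+E$, where $E$ is the weighted matching. This matrix has at most $d$ nonzero entries per row. Since $\|E\|\le\epsilon/2$, Weyl's inequality shows that it satisfies the constraint $\mathcal R^\epsilon$, even after rounding. Theorem 1.5 gives Item 2.

**Infinite $d$.** If $\chi(\mu_{J,h})$ is unbounded over the instances, the same argument with $\mu^*=\mu_{J,h}$ gives Item 2. Suppose instead that it is at most $\chi_0$. We use the following result of Chen and Eldan [CE22, Theorem 49].

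> Let $\nu$ be a distribution on $\{\pm1\}^N$, let $K$ be positive definite, and set $\nu_{s,v}(x)\propto e^{-sx^\top Kx+v^\top x}\nu(x)$. Suppose that $\chi(\nu_{s,v})\le\chi_0$ for all $s\in[0,1]$ and all $v$. Suppose also that Glauber dynamics for every $\nu_{1,v}$ has modified log-Sobolev constant at least $\varrho$. Then the constant for $\nu$ is at least $\varrho\,e^{-2\chi_0\|K\|}$.

Take $\nu=\mu_{J,h}$ and $K=(J+(\Gamma+1)I)/2$. Then $\nu_{s,v}=\mu_{(1-s)J,\,h+v}$ is again an instance, and $\nu_{1,v}$ is a product measure. So the modified log-Sobolev constant of $\nu$ is $\Omega(1/N)$.

Finally, $\|Jx\|_\infty\le\Gamma\sqrt N$ for $x\in\{\pm1\}^N$. Arguing as at the end of Lemma 3.1, once every vertex has been updated the density of the chain with respect to $\nu$ is at most $e^{O(N^{3/2})}$. The mixing time is therefore $O(N\log N)$. ∎

### 4.4 Proof of Theorem 1.4

Fix a small $\beta\in(0,b/2]$. For odd $k$, consider a block of $k$ spins with weight $e^{-\beta S^2/2}$, where $S$ is their sum. As $k\to\infty$, the variance $v_k$ of $S$ tends to $-2\vartheta'(\beta)/\vartheta(\beta)$, where by Poisson summation
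$$\vartheta(\beta)=\sum_{s\text{ odd}}e^{-\beta s^2/2}=\sqrt{\frac{\pi}{2\beta}}\,\sum_{j\in\mathbb Z}(-1)^je^{-\pi^2j^2/(2\beta)}.$$
The last sum is $1-2e^{-\pi^2/(2\beta)}+\cdots$, which has negative derivative for small $\beta$. So the limit of $v_k$ exceeds $1/\beta$, and we can fix $k$ with $\beta v_k>1$.

Take $m$ blocks and set
$$J=\beta\Big(1-\frac1m\Big)I-\beta\Big(I_m-\frac1m\mathbf 1\mathbf 1^\top\Big)\otimes\mathbf 1_k\mathbf 1_k^\top.$$
This matrix has zero diagonal, and its spectrum lies in $[-\beta k,\beta]$. The measure $\mu_{J,0}$ is the law of $m$ independent blocks reweighted by $e^{\beta T^2/(2m)}$, where $T$ is the total spin.

Since $\beta v_k>1$, the central limit theorem and Fatou's lemma show that the normalising constant of this reweighting diverges as $m\to\infty$. For fixed $K$, the event $T^2\le Km$ contributes at most $e^{\beta K/2}$ to it. Hence $T^2/m\to\infty$ in probability under $\mu_{J,0}$. As $T$ has mean zero,
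$$\chi(\mu_{J,0})\ge\frac{\operatorname{Var}(T)}{mk}\to\infty.$$
Fix a large $m$ and apply Theorem 1.5 with $\epsilon=\beta/2$. The resulting Ising models have spectrum in $[-\beta(k+1),2\beta]$, also after rounding. ∎

## References

[AJK+22] N. Anari, V. Jain, F. Koehler, H. T. Pham, T.-D. Vuong. Entropic independence: optimal mixing of down-up random walks. STOC 2022.

[AJK+24] N. Anari, V. Jain, F. Koehler, H. T. Pham, T.-D. Vuong. Universality of spectral independence with applications to fast mixing in spin glasses. SODA 2024.

[AK00] P. Alimonti, V. Kann. Some APX-completeness results for cubic graphs. *Theoret. Comput. Sci.*, 2000.

[ALO20] N. Anari, K. Liu, S. Oveis Gharan. Spectral independence in high-dimensional expanders and applications to the hardcore model. FOCS 2020.

[CCYZ25] X. Chen, Z. Chen, Y. Yin, X. Zhang. Rapid mixing at the uniqueness threshold. STOC 2025; arXiv:2411.03413.

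[CDG+15] X. Chen, M. Dyer, L. A. Goldberg, M. Jerrum, P. Lu, C. McQuillan, D. Richerby. The complexity of approximating conservative counting CSPs. *J. Comput. Syst. Sci.*, 2015.

[CE22] Y. Chen, R. Eldan. Localization schemes: a framework for proving mixing bounds for Markov chains. FOCS 2022; arXiv:2203.04163.

[CGG+23] A. Coja-Oghlan, A. Galanis, L. A. Goldberg, J. B. Ravelomanana, D. Štefankovič, E. Vigoda. Metastability of the Potts ferromagnet on random regular graphs. *Comm. Math. Phys.*, 2023; arXiv:2202.05777.

[CJM+26] X. Chen, Z. Ju, T. Miao, Y. Yin, X. Zhang. Edge-tilting field dynamics: rapid mixing at the uniqueness threshold and optimal mixing for Swendsen-Wang dynamics. arXiv:2604.10525.

[CLV21] Z. Chen, K. Liu, E. Vigoda. Optimal mixing of Glauber dynamics: entropy factorization via high-dimensional expansion. STOC 2021.

[EKZ22] R. Eldan, F. Koehler, O. Zeitouni. A spectral condition for spectral gap: fast mixing in high-temperature Ising models. *Probab. Theory Related Fields*, 2022.

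[Fri90] A. Frieze. On the independence number of random graphs. *Discrete Math.*, 1990.

[GKK24] A. Galanis, A. Kalavasis, A. V. Kandiros. On sampling from Ising models with spectral constraints. arXiv:2407.07645.

[GŠV15] A. Galanis, D. Štefankovič, E. Vigoda. Inapproximability for antiferromagnetic spin systems in the tree non-uniqueness region. *J. ACM*, 2015.

[GŠV16] A. Galanis, D. Štefankovič, E. Vigoda. Inapproximability of the partition function for the antiferromagnetic Ising and hard-core models. *Combin. Probab. Comput.*, 2016.

[GŠV26] A. Galanis, D. Štefankovič, E. Vigoda. Critical window for approximate counting in dense Ising models. arXiv:2603.21406.

[GŠVY16] A. Galanis, D. Štefankovič, E. Vigoda, L. Yang. Ferromagnetic Potts model: refined #BIS-hardness and related results. *SIAM J. Comput.*, 2016.

[GSZ26] H. Guo, D. A. Spielman, X. Zhang. Subgaussian vector balancing by an Ising model. arXiv:2610.18639.

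[JVV86] M. Jerrum, L. Valiant, V. Vazirani. Random generation of combinatorial structures from a uniform distribution. *Theoret. Comput. Sci.*, 1986.

[Kal05] O. Kallenberg. *Probabilistic Symmetries and Invariance Principles*. Springer, 2005.

[Kun24] D. Kunisky. Optimality of Glauber dynamics for general-purpose Ising model sampling and free energy approximation. SODA 2024.

[KŽ13] V. Kolmogorov, S. Živný. The complexity of conservative valued CSPs. *J. ACM*, 2013.

[LLY13] L. Li, P. Lu, Y. Yin. Correlation decay up to uniqueness in spin systems. SODA 2013.

[Sly10] A. Sly. Computational transition at the uniqueness threshold. FOCS 2010.

[SS14] A. Sly, N. Sun. Counting in two-spin models on $d$-regular graphs. *Ann. Probab.*, 2014.

[Wei06] D. Weitz. Counting independent sets up to the tree threshold. STOC 2006.

[WXY26] W. Wu, Y. Xu, K. Yang. The sharp uniqueness threshold for the antiferromagnetic Potts model on regular trees. arXiv:2611.32635.

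## A Proof of Lemma 2.4

Let $u$ be a unit eigenvector of $\operatorname{Cov}(\nu)$ with eigenvalue $\chi$. Let $\tau\ne0$ be a constant of sufficiently small absolute value. We prove the lower bound for the event $|Y-\tau(u,u)|\le L^{-1/4}$, with $\gamma=\tau^2/\chi$. Applying this to $\tau$ and to $-\tau$ gives the lemma.

**Changing the measure.** Define $\tilde\nu(x)=(1+\tau\langle u,\xi\rangle/\chi)\,\nu(x)$. This is a probability measure with $\mathbf E_{\tilde\nu}\xi=\tau u$, and
$$\mathrm{KL}(\tilde\nu\,\|\,\nu)\le\mathbf E_\nu(\tilde\nu/\nu-1)^2=\tau^2/\chi.$$
Let $\zeta=\xi-\tau u\in[-2,2]^n$ denote the spins centred under $\tilde\nu$. For small $\tau$ we have $\tilde\nu/\nu\in[0.9,1.1]$. So (2.1) gives $\chi(\tilde\nu_\theta)\le3\chi$ for $\|\theta\|_\infty\le1/\chi$. Integrating twice,
$$\mathbf E_{\tilde\nu}\,e^{\langle\theta,\zeta\rangle}\le e^{3\chi|\theta|^2/2}\quad\text{whenever }\|\theta\|_\infty\le1/\chi.\tag{A.1}$$

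**Recentring the edges.** Fix a type $i$. Let $d=\tau u_i$, and let $\tilde\nu_i$ be the $i$-th marginal of $\tilde\nu$. We claim that there are constants $\beta_i\in(0,2\beta)$, $\alpha_i\in\mathbb R$ and $\omega_i\ge\beta d^2/2$ such that, on an edge of type $i$,
$$1+\beta\xi\xi'=(1+\beta_i\zeta\zeta')\exp\big(\omega_i+\alpha_i(\zeta+\zeta')\big).\tag{A.2}$$

The coefficient of $xx'$ in the multilinear expansion of $\log(1+t\zeta\zeta')$ is $\frac14\sum_{x,x'}xx'\log(1+t\zeta\zeta')$. Its derivative in $t$ is positive, because $x\zeta>0$. When $\tau=0$ and $t=\beta$, it equals the corresponding coefficient of $\log(1+\beta\xi\xi')$. By the implicit function theorem, for small $\tau$ the two coefficients agree for some $t=\beta_i\in(0,2\beta)$. The two logarithms then differ by a symmetric affine function, which gives (A.2).

To bound $\omega_i$, let $p=(1+\beta\zeta\zeta')\,\tilde\nu_i\otimes\tilde\nu_i$. This is a probability measure under which $\zeta$ and $\zeta'$ have mean zero. Write
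$$\frac{1+\beta\xi\xi'}{1+\beta\zeta\zeta'}=1+T,\qquad T=\frac{\beta d(\zeta+\zeta')+\beta d^2}{1+\beta\zeta\zeta'}.$$
Then $\mathbf E_pT=\beta d^2$ and $|T|\le10\beta|d|$. By (A.2) and Jensen's inequality,
$$\omega_i\ge\mathbf E_p\log(1+T)\ge\beta d^2-100\beta^2d^2\ge\beta d^2/2.$$

**Typical configurations.** Group the copies according to their side and their set $I_a$. Let $\mathcal G$ be the set of configurations in which every group has empirical distribution within total variation distance $L^{-1/3}$ of $\tilde\nu$. Then $\tilde\nu^{\otimes4L}(\mathcal G)\to1$. On $\mathcal G$ the following hold:

- $|Y-\tau(u,u)|\le L^{-1/4}$ for large $L$;
- the average of $\zeta$ over the inner sites of each side and type is $o(1)$;
- $\nu^{\otimes4L}(x)\ge\tilde\nu^{\otimes4L}(x)\exp(-4L\tau^2/\chi-o(L))$.

Also $\sum_i\omega_i\ge\beta\tau^2/2=5\tau^2/\chi$. Therefore (A.2) gives
$$\mathbf E[W\mathbf 1_{\mathcal G}]\ge e^{\gamma L-o(L)}\,\tilde Z,\qquad\text{where }\tilde Z=\mathbf E_{\tilde\nu^{\otimes4L}}\Big[\mathbf 1_{\mathcal G}\prod_{\text{edges}}(1+\beta_i\zeta\zeta')\Big].$$
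It remains to show that $\tilde Z\ge e^{-o(L)}$ with probability $1-o(1)$ over the matchings.

**First moment.** Fix $x\in\mathcal G$. The measure $p_i=(1+\beta_i\zeta\zeta')\,\tilde\nu_i\otimes\tilde\nu_i$ has full support, and both its marginals are $\tilde\nu_i$. Let $D_i=\mathrm{KL}(p_i\,\|\,\tilde\nu_i\otimes\tilde\nu_i)=\mathbf E_{p_i}\log(1+\beta_i\zeta\zeta')$.

Choose a feasible $2\times2$ table of spin pairs along $\pi_i$ whose empirical distribution is $p_i+o(1)$. By Stirling's formula, this table occurs with probability $e^{-LD_i-o(L)}$. When it occurs, the product over the edges of type $i$ is $e^{LD_i+o(L)}$. The matchings are independent, so $\mathbf E_\pi\tilde Z\ge e^{-o(L)}$.

**Second moment.** For two configurations $x,\hat x$, let $U=(U^\ell,U^r)\in[-4,4]^{2n}$ list the averages of $\zeta\hat\zeta$ over the inner sites of each side and type. Suppose that $x,\hat x\in\mathcal G$. For type $i$, apply (2.2) to the matrix
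$$A_{ab}=(1+\beta_i\zeta_a\zeta_b)(1+\beta_i\hat\zeta_a\hat\zeta_b),$$
where $a$ and $b$ range over the left and right inner sites of that type. The average of row $a$ is $1+\beta_i^2\zeta_a\hat\zeta_aU_i^r+o(1)$. So the expected product over all edges is at most $\exp(L\sum_i\beta_i^2U_i^\ell U_i^r+o(L))$. Hence
$$\mathbf E_\pi\tilde Z^2\le e^{o(L)}\,\mathbf E\,e^{2\beta^2L|U|^2},$$
where $x$ and $\hat x$ are now independent samples from $\tilde\nu^{\otimes4L}$.

Condition on $\hat x$ and apply (A.1) to each copy. Since $|\hat\zeta|\le2$, this gives $\mathbf E\,e^{L\langle\theta,U\rangle}\le e^{6\chi L|\theta|^2}$ whenever $\|\theta\|_\infty\le1/(2\chi)$. For a possible value $z$ of $U$, take $\theta=4\beta^2z$. This choice is allowed, because $16\beta^2=1600/\chi^2\le1/(2\chi)$. Using $96\chi\beta^2=9600/\chi\le1$, we get
$$\Pr[U=z]\le\exp\big((-4\beta^2+96\chi\beta^4)L|z|^2\big)\le e^{-3\beta^2L|z|^2}.$$
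As $U$ takes $L^{O(1)}$ values, it follows that $\mathbf E_\pi\tilde Z^2\le e^{o(L)}$.

**Concentration.** By the Paley–Zygmund inequality, $\tilde Z\ge e^{-o(L)}$ with probability at least $e^{-o(L)}$. We boost this probability as in [Fri90]. Composing one $\pi_i$ with a transposition changes $\log\tilde Z$ by $O(1)$. Azuma's inequality for random permutations therefore gives, for every fixed $s>0$,
$$\Pr\nolimits_\pi\big[\,|\log\tilde Z-\mathbf E_\pi\log\tilde Z|>sL\,\big]\le2e^{-\Omega(s^2L)}.$$
Comparing the two bounds yields $\mathbf E_\pi\log\tilde Z\ge-o(L)$. The concentration bound then gives $\log\tilde Z\ge-o(L)$ with probability $1-o(1)$. ∎
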